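\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbf{C}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\zero}{\mathrm{Zero}}

\title[A second main theorem for pairs of curves]{A second main theorem for pairs of holomorphic curves with truncated counting functions and unicity problem for one hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For almost every hypersurface $D\subset\P^n(\C)$ of degree at least a constant times $n\log(n+1)$, we prove a second main theorem, in the form of a defect relation, for two holomorphic curves at once. Each point of the union of the two inverse images of $D$ is counted only once. It follows that a nonconstant meromorphic mapping $f:\C^m\to\P^n(\C)$ whose image is not in $D$ is determined by the set $f^{-1}(D)$ alone. No multiplicities, no nondegeneracy and no agreement of the mappings on this set are required.
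\end{abstract}

\def\thefootnote{\empty}
\footnotetext{2020 Mathematics Subject Classification: Primary 32H30; Secondary 30D35, 32Q45.\\
Key words and phrases: second main theorem, truncated counting function, unicity, unique range set.}

\maketitle

\section{Introduction}

Nevanlinna deduced from his second main theorem that a nonconstant meromorphic function is determined by the inverse images of five values, without regard to multiplicities. The standard extensions to mappings into $\P^n(\C)$ need more information. Fujimoto \cite{Fu} uses the multiplicities. Smiley \cite{Sm} ignores them, but assumes that the two mappings already agree on the inverse images. A typical later result of this second kind reads as follows.

\medskip\noindent
\textbf{Theorem A} (Si Duc Quang \cite[Theorem 1.3]{Q}). {\it Let $f:\C^m\to\P^n(\C)$ be meromorphic. Let $a_1,\dots,a_q$ be slowly moving hyperplanes in general position, such that the zero sets of the functions $(f,a_i)$ meet pairwise in codimension at least two. Suppose that $(g,a_i)$ and $(f,a_i)$ have the same zero set for each $i$, and that $g=f$ on these sets. If $q>3n^2+n+2$, then $g=f$.}
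\medskip

The hypothesis $g=f$ bounds the number of shared points by the number of zeros of $f\wedge g$. Without it, one needs a second main theorem which sees both mappings.

The problem is harder still when only the inverse image of a single hypersurface is given. For $n=1$ this is the problem of unique range sets, which goes back to Gross \cite{Gro}. Special sets with $11$ elements are known when multiplicities are counted \cite{FR}, and with $17$ elements when they are ignored \cite{Ba}. For $n\ge2$, Shirosaki \cite{Sh} constructed special hypersurfaces which determine algebraically nondegenerate mappings when multiplicities are counted. For one curve and a generic hypersurface, there is the following estimate.

\medskip\noindent
\textbf{Theorem B} (Huynh--Vu--Xie \cite{HVX}). {\it Let $\{F=0\}\subset\P^n(\C)$ be a generic hypersurface of degree $d\ge15(5n+1)n^n$. Every algebraically nondegenerate holomorphic curve $f$ satisfies
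$$T_f(r)\le N^{[1]}_{F(f)}(r)+O(\log T_f(r)+\log r)$$
outside a set of radii of finite measure.}
\medskip

The purpose of this paper is to prove an estimate for two curves, with a coefficient close to $d$. Throughout, ``almost every'' refers to Lebesgue measure on the space of forms of degree $d$.

\begin{theorem}\label{1.1}
For every $0<\varepsilon<1$ there is a constant $C_\varepsilon$ with the following property. Let $n\ge1$ and $d\ge C_\varepsilon\,n\log(n+1)$. Then for almost every form $F$ of degree $d$ in $n+1$ variables, the inequality
$$\limsup_{r\to\infty}\frac{N^{[1]}_{F(f)F(g)}(r)}{T_f(r)+T_g(r)}\ge(1-\varepsilon)d$$
holds for all distinct holomorphic curves $f,g:\C\to\P^n(\C)$, not both constant, with $F(f)F(g)\not\equiv0$.
\end{theorem}

\noindent\textit{Remark.} 1) The exceptional set of forms does not depend on $f$ and $g$. By the first main theorem, the upper limit is at most $d$.

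2) The degree bound has the right order of growth, up to the logarithm. A general hypersurface of degree $2n$ meets some line in at most two points \cite{Z}, so there are distinct nonconstant curves omitting it.

3) We do not show that the exceptional set is contained in an algebraic subset, and our constant $C_\varepsilon$ is very large. Unions of hyperplanes and moving targets are not covered.

\medskip
Take $g$ constant, or compare the union of the two inverse images with their intersection. The first main theorem then gives the following.

\begin{corollary}\label{1.2}
Let $F,f,g$ be as in Theorem \ref{1.1}, with $f$ nonconstant. Let $N_{f,g}(r)$ count the common zeros of $F(f)$ and $F(g)$, each once. Then
$$\limsup_{r\to\infty}\frac{N^{[1]}_{F(f)}(r)}{T_f(r)}\ge(1-\varepsilon)d,\qquad
\liminf_{r\to\infty}\frac{N_{f,g}(r)}{T_f(r)+T_g(r)}\le\varepsilon d.$$
\end{corollary}

Our main application is to the unicity problem. Let $D=\{F=0\}$, and let $f:\C^m\to\P^n(\C)$ be meromorphic. Denote by $\mathcal F(f,D)$ the set of meromorphic mappings $g:\C^m\to\P^n(\C)$ such that $\zero\,F(g)=\zero\,F(f)$ as sets, for reduced representations of $f$ and $g$.

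\begin{theorem}\label{1.3}
There is an absolute constant $C$ such that, for $n\ge1$ and $d\ge Cn\log(n+1)$, almost every hypersurface $D\subset\P^n(\C)$ of degree $d$ has the following property. For every $m\ge1$ and every nonconstant meromorphic mapping $f:\C^m\to\P^n(\C)$ whose image is not contained in $D$, we have $\mathcal F(f,D)=\{f\}$.
\end{theorem}

Even for $n=1$, we know of no earlier proof that almost every set of a given large cardinality has this property.

The proof varies the hypersurface, as Clemens, Ein and Voisin did for algebraic curves (see \cite{V}). Entire curves need not deform with the hypersurface, and a quantitative Sard lemma in the spirit of Yomdin \cite{Y} takes the place of the deformation. The closest work is the preprint \cite{K}, on the Kobayashi hyperbolicity of almost every hypersurface and of its complement in degrees linear in $n$. One idea used below appears there: an excessively large exceptional family yields a moving space of linear functionals containing a point evaluation, and the height of that space satisfies incompatible upper and lower bounds. Here we carry two evaluations at once, and we make the variation preserve all multiple and common zeros. Since the two curves may come very close to each other, Brody's lemma is not suitable, and we average over discs instead. No result of \cite{K} is used.

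\section{Basic notions and auxiliary results from Nevanlinna theory}

\noindent{\bf (a)} Counting functions.

We write $\Delta(r)$ for the closed disc $|z|\le r$ and $M_r(u)$ for the mean of $u$ on its boundary. We put $M=M_1$, and $\|\cdot\|_2$ is the $L^2$ norm on the unit circle. For an entire function $y\not\equiv0$, $N_y(r)$ is the usual counting function of its zeros, and $N^{[1]}_y(r)$ counts each zero once. Jensen's formula gives $N_y(r)=M_r(\log|y|)+O(1)$.

If $y$ is holomorphic on $\Delta(1)$ and $y(0)\ne0$, we put
$$\sN(y)=\sum_{y(a)=0,\ |a|\le1}\log\frac1{|a|}=M(\log|y|)-\log|y(0)|.$$
The same sum without multiplicities is denoted by $\sN^{[1]}(y)$.

\medskip\noindent{\bf (b)} The first main theorem.

Let $V=\C^{n+1}$, with its Euclidean norm. Let $S_j$ be the space of forms of degree $j$ on $V$, with the Euclidean norm of the coefficients, so that $|F(x)|\le\|F\|\,\|x\|^j$. We identify a holomorphic curve with a reduced representation $f:\C\to V\setminus\{0\}$. Then $T_f(r)=M_r(\log\|f\|)+O(1)$. If $F\in S_d$ and $F(f)\not\equiv0$, then $N_{F(f)}(r)\le dT_f(r)+O(1)$.

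For a holomorphic map $p:\Delta(1)\to V\setminus\{0\}$ we put
$$\sT(p)=M(\log\|p\|)-\log\|p(0)\|.$$
The mean of $\log|\ell(x)|$ over the unit sphere of linear forms $\ell$ is $\log\|x\|-c_n$, for a constant $c_n$. Hence the mean of $\sN(\ell(p))$ is $\sT(p)$.

\medskip\noindent{\bf (c)} Division by a polynomial.

\begin{lemma}\label{2.1}
Let $\Pi$ be a monic polynomial of degree $\kappa$ with all roots in $\Delta(r)$. Let $h$ be a vector-valued holomorphic function on $\Delta(4r)$ with $\|h\|\le1$. Then $h=h_0+\Pi h_1$, where $h_0$ is a polynomial of degree less than $\kappa$, and $h_1$ is holomorphic with $\|h_1\|\le2(3r)^{-\kappa}$ on $\Delta(2r)$.
\end{lemma}

This follows from Hermite's formula
$$h_1(z)=\frac1{2\pi i}\int_{|\zeta|=4r}\frac{h(\zeta)\,d\zeta}{\Pi(\zeta)(\zeta-z)}.$$

\medskip\noindent{\bf (d)} Two algebraic results.

The first is a special case of Green's hyperplane restriction theorem.

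\begin{lemma}[\cite{Gr}]\label{2.2}
If $W\subset S_j$ has codimension at most $j$, then $W+\ell S_{j-1}=S_j$ for a general linear form $\ell$.
\end{lemma}

The second is the two-homogeneous B\'ezout theorem.

\begin{lemma}[see \cite{MS}]\label{2.3}
A system of $a+l$ polynomial equations on $\C^a\times\C^l$, of bidegrees at most $(a_i,b_i)$, has no more isolated solutions than the coefficient of $X^aY^l$ in $\prod_i(a_iX+b_iY)$.
\end{lemma}

\section{Proof of Theorem \ref{1.1}}

We need three lemmas. The first says that a polynomial system which has bounded solutions for many parameters can be varied, at moderate cost, in most parameter directions.

\begin{lemma}\label{sard}
Let $\Phi(t,u,v)=\Phi_0(t,u)+\Phi_1(t,u)v$ be a polynomial map from $\R^a\times\R^b\times\R^{b_1}$ to $\R^l$, where the entries of $\Phi_0,\Phi_1$ have degree at most $\delta\ge1$. Let $E$ be a compact subset of the unit ball of $\R^a$, of measure $|E|>0$. Suppose that for each $t\in E$ the equation $\Phi=0$ has a solution $w=(u,v)$ with $|w|\le1$. Put
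$$\Lambda=|E|^{-1}\bigl(6(a+b+b_1+l)\bigr)^a(4\delta)^{a+b}\binom{a+b+l}{l}.$$
Then for each integer $1\le c\le a$ there are a solution $(t,w)$ with $t\in E$ and $|w|\le3$, a subspace of $\R^a$ of codimension $c-1$, and a linear map $\dot t\mapsto\dot w$ on this subspace, of norm at most $\Lambda^{1/c}$, such that $d\Phi_{(t,w)}(\dot t,\dot w)=0$.
\end{lemma}

\noindent\textbf{Proof.} Fix $\varrho>0$. For $\sigma=(\sigma_u,\sigma_v)$ with $|\sigma|\le1/2$, consider the function
$$w\longmapsto|w-\sigma|^2+\varrho^2|\Phi(t,w)|^2.$$
For $t\in E$ it has a minimum point, and there $|w|\le2$ and $\varrho|\Phi|\le2$. Its critical points are the solutions of $w+\varrho^2(\partial_w\Phi)^{\top}\Phi=\sigma$. By the theorems of Sard and Fubini, we can fix $\sigma$ so that all critical points are nondegenerate for almost every $t$.

Let $\Sigma$ be the set of pairs $(t,w)$ such that $w$ is a nondegenerate critical point and $|t|,|w|,\varrho|\Phi|<3$. It is a manifold with local coordinates $t$, and its projection covers almost all of $E$. Put $\Psi=(t,w,\varrho\Phi)$ on $\Sigma$. Let $\Psi_I$ consist of any $a$ of the coordinates of $\Psi$.

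We count the regular points in a fibre of $\Psi_I$. With $\nu=\varrho^2\Phi$, the critical point equations become
$$v=\sigma_v-\Phi_1^{\top}\nu,\qquad u+(\partial_u\Phi)^{\top}\nu=\sigma_u,\qquad \nu=\varrho^2(\Phi_0+\Phi_1v).$$
Eliminate $v$ by the first equation, and add the $a$ equations of the fibre. In the unknowns $((t,u),\nu)$ we obtain $a+b$ equations of bidegree at most $(2\delta,2)$ and $l$ equations of bidegree at most $(2\delta,1)$. The regular points of the fibre are nondegenerate solutions, hence isolated complex solutions. By Lemma \ref{2.3} their number is at most
$$(2\delta)^{a+b}\sum_i2^i\binom{a+b}{i}\binom li\le(4\delta)^{a+b}\binom{a+b+l}{l}.$$

The area formula bounds $\int_\Sigma|\det\partial_t\Psi_I|\,dt$ by $6^a$ times this number. By the Cauchy--Binet formula, the product of the singular values of $\partial_t\Psi$ is at most $\sum_I|\det\partial_t\Psi_I|$. So this product is at most $\Lambda$ at some point of $\Sigma$ over $E$. All the singular values are at least $1$. Hence, on a subspace of codimension $c-1$,
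$$|\dot w|\le\Lambda^{1/c}|\dot t|,\qquad|d\Phi(\dot t,\dot w)|\le\varrho^{-1}\Lambda^{1/c}|\dot t|.$$
Also $|\Phi|<3/\varrho$ at this point. Let $\varrho\to\infty$ and pass to a subsequence along which the points, the subspaces and the linear maps converge. \hfill$\square$

\medskip
The second lemma bounds from below the height of a moving space of functionals which contains two evaluations.

\begin{lemma}\label{height}
Let $1\le k\le d$, and let $p_1,p_2:\Delta(1)\to V\setminus\{0\}$ be holomorphic with $p_1\wedge p_2\not\equiv0$. Let $\Theta:\Delta(1)\to\bigwedge^kS_d^*$ be holomorphic with $\Theta(0)\ne0$. Suppose that, wherever $\Theta(z)\ne0$, it is decomposable and its $k$-plane contains the evaluations at $p_1(z)$ and at $p_2(z)$. Then
$$(d-k)\bigl(\sT(p_1)+\sT(p_2)\bigr)\le M(\log\|\Theta\|)-\log\|\Theta(0)\|+O(1),$$
where $O(1)$ depends only on $n$ and $d$.
\end{lemma}

\noindent\textbf{Proof.} Dividing out the zeros of $\Theta$ does not increase the right side, so we assume that there are none. For linear forms $\ell=(\ell_1,\dots,\ell_{d-k})$, let $\Theta^\ell\in\bigwedge^kS_k^*$ be the pull-back of $\Theta$ under multiplication by $\ell_1\cdots\ell_{d-k}$.

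Let $W\subset S_d$ be the annihilator of the plane $\Theta(0)$. By Lemma \ref{2.2}, $W+\ell_1S_{d-1}=S_d$ for general $\ell_1$. Then $\{G\in S_{d-1}:\ell_1G\in W\}$ again has codimension $k$. Repeating the argument gives $W+\ell_1\cdots\ell_{d-k}S_k=S_d$ for general $\ell$. Thus $\Theta^\ell(0)$ is a nonzero multihomogeneous polynomial in $\ell$.

By compactness of the Grassmannian, the norm of this polynomial is at least a fixed multiple of $\|\Theta(0)\|$. Its degree is bounded, so the mean of $\log\|\Theta^\ell(0)\|$ over unit forms $\ell_i$ is at least $\log\|\Theta(0)\|-O(1)$.

For almost every $\ell$, the zeros in $\Delta(1)$ of all the functions $\ell_i(p_j)$ are simple and pairwise distinct. Here we use that $p_1\wedge p_2$ has only finitely many zeros. At a zero of $\ell_i(p_j)$, the evaluation at $p_j(z)$ is a nonzero element of the plane $\Theta(z)$ which kills $\ell_1\cdots\ell_{d-k}S_k$. So $\Theta^\ell$ vanishes there, and Jensen's inequality gives
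$$\sum_{i,j}\sN(\ell_i(p_j))\le M(\log\|\Theta\|)-\log\|\Theta^\ell(0)\|+O(1).$$
Taking the mean over $\ell$ proves the lemma. \hfill$\square$

\medskip
The third lemma is the main estimate, on a disc.

\begin{lemma}\label{disc}
For every $0<\eta<1$ there is a constant $C(\eta)$ with the following property. If $d\ge C(\eta)n\log(n+1)$, then for almost every $F\in S_d$ with $\|F\|\le1$ there is a number $\tau_0$ such that
\begin{equation}\label{main}
d\bigl(\sT(f_1)+\sT(f_2)\bigr)\le\sN^{[1]}\bigl(F(f_1)F(f_2)\bigr)+\eta d\tau
\end{equation}
for all integers $\tau\ge\tau_0$ and all holomorphic $f_1,f_2:\Delta(32)\to V\setminus\{0\}$ satisfying
\begin{equation}\label{size}
\|f_j\|\le1,\qquad\|f_1(0)\wedge f_2(0)\|\ge e^{-\tau},\qquad|F(f_j(0))|\ge e^{-d\tau}.
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Fix a compact set $\mathcal K$ of forms of norm at most $1$ which define smooth hypersurfaces. Let $E_\tau$ be the set of $F\in\mathcal K$ for which some pair satisfies (\ref{size}) and violates (\ref{main}). By the Borel--Cantelli lemma, it suffices to show that $E_\tau$ has outer measure at most $e^{-\tau}$ for large $\tau$. Suppose that this fails for arbitrarily large $\tau$.

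Put $L=K\log d$, where $K\ge12$ will be chosen in terms of $\eta$. We assume $d\ge\max\{3,L\}$. Below, $C$ and $C_1$ are absolute constants. The constants in $O(\cdot)$ may depend on $n,d,\eta,\mathcal K$, but not on $\tau$ or on the pair. The index $j$ takes the values $1,2$.

\medskip\noindent{\it Step 1. A polynomial model of the pair.} Take $F\in E_\tau$ and a violating pair. We attach the following objects to it.
\begin{itemize}
\item A unit linear form $\ell_j$ with $M(\log|\ell_j(f_j)|)\ge M(\log\|f_j\|)-c_n$. Let $A_j$ be the monic polynomial whose roots are the zeros of $\ell_j(f_j)$ in $\Delta(1)$, with multiplicities.
\item The monic polynomial $B_j$ whose roots are the zeros of $F(f_j)$ in $\Delta(1)$, with multiplicities. Let $R$ be the monic squarefree polynomial with the same roots as $B_1B_2$, and put $P=B_1B_2/R$.
\item A coordinate $\mu$ of the exterior product with $|\mu(f_1,f_2)(0)|\ge e^{-\tau-O(1)}$. Let $\Pi_0$ be the monic polynomial whose roots are the zeros of $\mu(f_1,f_2)$ in $\Delta(8)$, with multiplicities.
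\end{itemize}
For large $\tau$, Jensen's formula shows that $A_j$ and $\Pi_0$ have degree at most $\tau$, and that $\deg B_j\le d\tau$.

The function $\mu(f_1,f_2)/\Pi_0$ is bounded by $1$ and has no zeros in $\Delta(8)$. Its modulus at $0$ is at least $e^{-4\tau}$. By Harnack's inequality, its modulus is at least $e^{-12\tau}$ on $\Delta(4)$.

Let $\kappa_1=\lceil6L\tau\rceil$. Let $\Pi$ be the product of $\Pi_0A_1A_2$ and the positive power of $z$ which makes the degree $\kappa_1$. Divide $f_j$ by $\Pi$ using Lemma \ref{2.1} with $r=8$, and add to the remainder a small general constant vector times $\Pi$. This gives polynomial maps $p_j$ of degree at most $\kappa_1$, without zeros in $\C$, such that $p_j-f_j$ is divisible by $\Pi$ and
$$\Bigl\|\frac{p_j-f_j}{\mu(f_1,f_2)}\Bigr\|=O(2^{-\kappa_1}e^{12\tau})=O(e^{-2L\tau})\quad\text{on }\Delta(4).$$
Define a holomorphic family of endomorphisms of $V$ on $\Delta(4)$ by
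$$\Xi x=\frac{\mu(x,f_2)(p_1-f_1)+\mu(f_1,x)(p_2-f_2)}{\mu(f_1,f_2)}.$$
Then $\|\Xi\|=O(e^{-2L\tau})$ and $p_j=(1+\Xi)f_j$ for both $j$. Hence the moving form $G^0=F-F\circ(1+\Xi)^{-1}$ satisfies
$$\|G^0\|=O(e^{-2L\tau}),\qquad(F-G^0)(p_j)=F(f_j).$$

Let $\kappa_2=\lceil Ld\tau\rceil$. Apply Lemma \ref{2.1} with $r=1$ to $G^0$ and to the product of $B_1B_2$ with the positive power of $z$ which makes the degree $\kappa_2$. Call the remainder $G$; it is a polynomial in $z$ with values in $S_d$. Put $y_j=(F-G)(p_j)$. Then $y_j$ is a polynomial divisible by $B_j$, and $y_j(0)=F(f_j(0))$. On $\Delta(1)$ we have
$$\|G\|=O(e^{-2L\tau}),\qquad|y_j-F(f_j)|=O\bigl((2/3)^{\kappa_2}\bigr).$$

Next we choose a weight for $y_j$. Let $h_j$ be the Poisson integral of $\log|F(f_j)|$ on the circle $|z|=1+\eta/8$. Then $\log|F(f_j)|\le h_j\le0$ and $h_j(0)\ge-d\tau$. By convexity of the circular means,
$$h_j(0)\le M(\log|F(f_j)|)+\eta d\tau/8.$$
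By Harnack's inequality, the restrictions of the functions $h_j/(d\tau)$ to the unit circle lie in a compact family which depends only on $\eta$. So there is a finite set of continuous functions on the circle, depending only on $\eta$, which contains a function $\phi_j$ with
\begin{equation}\label{weight}
\log|F(f_j)|\le d\tau\phi_j,\qquad d\tau M(\phi_j)\le M(\log|F(f_j)|)+\eta d\tau/4.
\end{equation}
If $K$ is large in terms of $\eta$, then $|y_j|=O(e^{d\tau\phi_j})$ on the circle.

Finally, define the integers
\begin{gather*}
\alpha_j=\lfloor M(\log|\ell_j(f_j)|)\rfloor,\qquad\beta_j=\lceil\log\|f_j(0)\|\rceil,\\
\gamma_j=\lfloor\log|F(f_j(0))|\rfloor,\qquad\omega=\lceil\log|P(0)|\rceil,
\end{gather*}
and put
$$X=\omega+\sum_j\bigl(d\tau M(\phi_j)-\gamma_j\bigr).$$
We have $\sN^{[1]}(F(f_1)F(f_2))=\log|P(0)|+\sum_j\sN(F(f_j))$. So (\ref{weight}) and the failure of (\ref{main}) give the first of the two inequalities
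\begin{equation}\label{violation}
d\sum_j(\alpha_j-\beta_j)\ge X+\frac{\eta d\tau}2-O(1),\qquad\sum_j(\alpha_j-\beta_j)\le\tau.
\end{equation}
The second follows from (\ref{size}).

We call these integers, together with $\mu$, $\phi_j$, $\deg A_j$ and $\deg P$, the \emph{type} of the pair. The integers are $O(\tau)$, so there are $\tau^{O(1)}$ types. Fix a type which occurs on a set of forms $F$ of outer measure at least $\tau^{-O(1)}e^{-\tau}$.

\medskip\noindent{\it Step 2. Varying the model.} The objects above extend to a solution of the following system, in which a prime denotes $d/dz$:
\begin{gather}
y_j=(F-G)(p_j),\qquad y_j=B_jU_j,\label{E1}\\
RB_j'=Q_jB_j,\qquad PR=B_1B_2,\qquad q_3R+q_4R'=1,\label{E2}\\
\ell_j(p_j)=A_jW_j,\qquad q_j\cdot p_j=1,\label{E3}\\
s_jW_j(0)=1,\qquad s_{j+2}\,y_j(0)=1,\qquad s_5\,\mu(p_1,p_2)(0)=1.\label{E4}
\end{gather}
We add the equations saying that $A_j$ and $P$ are monic of the prescribed degrees. The $s_i$ are scalars, and $q_1,q_2$ are vectors of polynomials. The degree bounds on the unknown polynomials are
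\begin{itemize}
\item $\kappa_1$ for $p_j,q_j,W_j$, and $\kappa_2$ for $G$;
\item $8Ld\tau$ for $y_j,U_j$;
\item $2d\tau$ for $B_j,R,Q_j,q_3,q_4$.
\end{itemize}
The vector $q_j$ exists because two general linear combinations of the components of $p_j$ are coprime. Since $zA_j$ divides $p_j-f_j$, Jensen's formula gives $\log|W_j(0)|=M(\log|\ell_j(f_j)|)$.

For this solution, each of the following quantities is $O(1)$:
\begin{equation}\label{bounds}
\begin{gathered}
\|p_j\|_2,\quad e^{-\beta_j}\|p_j(0)\|,\quad\|\ell_j\|,\quad e^{-\omega}|P(0)|,\quad e^{L\tau}\|G\|_2,\\
\|e^{-d\tau\phi_j}y_j\|_2,\quad e^{\alpha_j}|s_j|,\quad e^{\gamma_j}|s_{j+2}|,\quad e^{-\tau}|s_5|.
\end{gathered}
\end{equation}
Define a Hermitian norm on the space of unknowns as follows. Its square is the sum of the squares of the quantities (\ref{bounds}), plus $\epsilon_0$ times the sum of the squared moduli of all coefficients. Outer measure is continuous along increasing unions. So, for small enough $\epsilon_0>0$ depending on $\tau$, the system has a solution of norm $O(1)$ for all $F$ in a compact subset of $\mathcal K$ of measure at least $\tau^{-O(1)}e^{-\tau}$. The value of $\epsilon_0$ will play no further role.

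Rescale the norm by a constant, and apply Lemma \ref{sard} in orthonormal real coordinates, with
$$t=F,\qquad u=(p_j,\ell_j,A_j,B_j,R,P,s_i),\qquad v=(G,y_j,U_j,W_j,Q_j,q_i).$$
The system is affine in $v$. We have $a=O(1)$, $b_1=O(\tau)$ and
$$\delta\le d+1,\qquad b\le C(nL+d)\tau,\qquad l\le CLd\tau.$$
It follows that $\log\Lambda\le C_1(nL+d)\tau\log d$ for large $\tau$. Take
$$c=\lceil2C_1(nL+d)(\log d)/L\rceil\le2C_1n\log d+2C_1d/K+1,$$
so that $\Lambda^{1/c}\le e^{L\tau/2}$.

We now fix $K$, requiring also $K\ge16C_1/\eta$. Then we choose $C(\eta)$ so large that the hypothesis on $d$ implies $d\ge\max\{3,L\}$ and
\begin{equation}\label{choice}
(c+2n+2)+(n+1)L+4n+3\le\eta d/4.
\end{equation}

Lemma \ref{sard} gives a new form $F\in\mathcal K$ and a new solution of the system, for which the quantities (\ref{bounds}) are $O(1)$. From now on all letters refer to this new solution. The type is unchanged, so (\ref{violation}) still holds.

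The real subspace given by the lemma contains a complex subspace $\cG_0\subset S_d$ of complex codimension less than $c$. The system is holomorphic, so we may lift an orthonormal basis of $\cG_0$ and extend complex linearly. Thus each $\dot F\in\cG_0$ extends to a solution $(\dot F,\dot p_j,\dot G,\dot y_j,\dots)$ of the linearized system. This solution depends complex linearly on $\dot F$ and has norm $O(e^{L\tau/2})\|\dot F\|$.

We record some properties of the new solution. The maps $p_j$ have no zeros, $R$ is squarefree, and
\begin{equation}\label{centre0}
\|p_j(0)\|=O(1),\quad\|p_1(0)\wedge p_2(0)\|\ge e^{-\tau-O(1)},\quad|y_j(0)|\ge e^{\gamma_j-O(1)}.
\end{equation}
A monic polynomial has nonnegative logarithmic mean on the unit circle. So (\ref{E3}) gives $M(\log\|p_j\|)\ge\log|W_j(0)|-O(1)$. Together with (\ref{E4}) and (\ref{bounds}), this yields
\begin{equation}\label{char}
\sT(p_j)\ge\alpha_j-\beta_j-O(1).
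\end{equation}

\medskip\noindent{\it Step 3. A moving space of functionals.} Write $F_z=F-G(z)$. Let $J\subset S_d$ consist of the forms $\nabla F(x)\cdot Zx$ with $Z\in\mathrm{End}\,V$. The partial derivatives of $F$ form a regular sequence of degree $d-1\ge2$, so they have no linear syzygy. Hence such a form determines $Z$, with a bound which is uniform on $\mathcal K$.

Put $\cG=J\oplus(\cG_0\cap J^\perp)$. It has codimension less than $c$ in $S_d$. We define a linear map $\Gamma_z:S_d\to S_d$, and variations depending linearly on $\dot F\in\cG$, as follows.
\begin{itemize}
\item For $\dot F\in\cG_0\cap J^\perp$, use the variations from Step 2 and put $\Gamma_z\dot F=\dot F-\dot G(z)$.
\item For $\dot F=-\nabla F(x)\cdot Zx$, put $\dot p_j=Zp_j$ and $\Gamma_z\dot F=-\nabla F_z(x)\cdot Zx$. Put $\dot y_j=\dot B_j=\dot U_j=\dot R=\dot Q_j=0$.
\item On $\cG^\perp$, let $\Gamma_z$ be the identity.
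\end{itemize}
The supremum on $\Delta(1)$ of a polynomial of degree $O(\tau)$ is $O(\sqrt\tau)$ times its $L^2$ norm. So $\Gamma_z=\mathrm{id}+o(1)$ uniformly on $\Delta(1)$.

Define the functional $e_j(\dot F)=(\Gamma_z\dot F)(p_j)$. On $\cG$ we have
\begin{gather}
\dot y_j=e_j+\nabla F_z(p_j)\cdot\dot p_j=\dot B_jU_j+B_j\dot U_j,\label{L1}\\
\dot RB_j'+R\dot B_j'=\dot Q_jB_j+Q_j\dot B_j.\label{L2}
\end{gather}

Choose a unit linear form $\lambda_j$ with $\lambda_j(p_j(0))=\|p_j(0)\|$, and put
$$\rho_j=\lambda_j(p_j)\dot p_j-\lambda_j(\dot p_j)p_j,\qquad\tilde e_j=\lambda_j(p_j)\dot y_j-d\,\lambda_j(\dot p_j)y_j.$$
The vector $\rho_j$ lies in $\ker\lambda_j$. In an orthonormal basis of this kernel it has $n$ components, which are functionals on $\cG$. Let $\rho$ be the exterior product of the $2n$ components of $\rho_1$ and $\rho_2$.

By (\ref{L1}) and Euler's identity, $\lambda_j(p_j)e_j=\tilde e_j-\nabla F_z(p_j)\cdot\rho_j$. Therefore
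\begin{equation}\label{theta}
\theta:=\rho\wedge\tilde e_1\wedge\tilde e_2=\lambda_1(p_1)\lambda_2(p_2)\,\rho\wedge e_1\wedge e_2.
\end{equation}
This is a polynomial in $z$ with values in $\bigwedge^{2n+2}\cG^*$. The first expression for $\theta$, the bounds on the variations, and the concavity of the logarithm give
\begin{equation}\label{upper}
M(\log\|\theta\|)\le d\tau\sum_jM(\phi_j)+(n+1)L\tau+O(\log\tau).
\end{equation}

\begin{claim}\label{div}
The polynomial $P$ divides $\theta$.
\end{claim}

Indeed, $B_j\not\equiv0$ because $y_j(0)\ne0$. By (\ref{E2}), every root of $B_j$ is a root of $R$. Equation (\ref{L2}) can be written as
$$\Bigl(\frac{\dot B_j}{B_j}\Bigr)'=\frac{\dot Q_j}{R}-\frac{\dot R}{R}\,\frac{B_j'}{B_j}.$$
Let $z_0$ be a root of $R$, necessarily simple, at which $B_j$ has order $m_j\ge0$. Comparing poles gives
$$\frac{\dot B_j}{B_j}=\frac{m_j\,\dot R(z_0)}{R'(z_0)(z-z_0)}+\text{(holomorphic)}.$$
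By (\ref{L1}), $\tilde e_j/B_j$ differs from $\lambda_j(p_j)U_j\dot B_j/B_j$ by a polynomial. So $\tilde e_1/B_1$ and $\tilde e_2/B_2$ have at most simple poles at $z_0$. Their residues are multiples of the same functional $\dot R(z_0)$. Hence their exterior product also has at most a simple pole there. It follows that $R\,\tilde e_1\wedge\tilde e_2/(B_1B_2)=\tilde e_1\wedge\tilde e_2/P$ has no poles, which proves the claim.

\begin{claim}\label{centre}
$\log\|\theta(0)\|\ge\gamma_1+\gamma_2-(4n+3)\tau-O(1)$.
\end{claim}

Indeed, put $x_j=p_j(0)$. Let $\xi$ run through an orthonormal basis of $V$ containing $x_j/\|x_j\|$. For each $\xi$ choose $Z\in\mathrm{End}\,V$ with $Zx_j=\|x_j\|\xi$ and $Zx_{3-j}=0$. By (\ref{centre0}), we can take $\|Z\|=O(e^\tau)$. Doing this for both $j$ gives $2n+2$ elements of $J$, each of norm $O(e^\tau)$.

Evaluate the functionals at $z=0$ on one of these elements. Both $\rho_{3-j}$ and $e_{3-j}$ vanish. If $\xi\perp x_j$, then $\rho_j=\|x_j\|^2\xi$. If $\xi=x_j/\|x_j\|$, then $\rho_j=0$ and $e_j=-d\,y_j(0)$. By the second expression in (\ref{theta}), the value of $\theta(0)$ on the $2n+2$ elements has modulus
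$$d^2\,|y_1(0)y_2(0)|\,\bigl(\|x_1\|\,\|x_2\|\bigr)^{2n+1}.$$
Since $\|x_1\|\,\|x_2\|\ge\|x_1\wedge x_2\|$, the claim follows from (\ref{centre0}).

\medskip\noindent{\it Step 4. The contradiction.} Extend the functionals in $\theta$ by zero on $\cG^\perp$. Let $\Omega$ be the exterior product of an orthonormal basis of the annihilator of $\cG$. Let $\Theta(z)$ be the pull-back of $\Omega\wedge\theta(z)/P(z)$ by $\Gamma_z^{-1}$. It has exterior degree $k\le c+2n+2\le d$.

By Claims \ref{div} and \ref{centre}, $\Theta$ is holomorphic on $\Delta(1)$ and $\Theta(0)\ne0$. Its norm is comparable with $\|\theta/P\|$. The functional $e_j\circ\Gamma_z^{-1}$ is the evaluation at $p_j(z)$. So, by (\ref{theta}) and continuity, $\Theta$ satisfies the hypothesis of Lemma \ref{height}.

We also have $M(\log|P|)\ge0$ and $\log|P(0)|\le\omega+O(1)$. Lemma \ref{height}, together with (\ref{char}), (\ref{upper}) and Claim \ref{centre}, now gives
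$$(d-k)\sum_j(\alpha_j-\beta_j)\le X+\bigl((n+1)L+4n+3\bigr)\tau+O(\log\tau).$$
Comparing with (\ref{violation}) and (\ref{choice}), we obtain
$$\frac{\eta d\tau}2\le\bigl(k+(n+1)L+4n+3\bigr)\tau+O(\log\tau)\le\frac{\eta d\tau}4+O(\log\tau).$$
This is false for large $\tau$. The lemma is proved. \hfill$\square$

\medskip\noindent\textbf{Proof of Theorem \ref{1.1}.} Put $H=6/\varepsilon$, $\eta=H^{-67}/4$ and $C_\varepsilon=C(\eta)$. The assertion does not change when $F$ is multiplied by a nonzero constant. So we may assume that $\|F\|\le1$ and that $F$ satisfies the conclusion of Lemma \ref{disc}.

Suppose that $f,g$ violate the theorem. Normalize them by $\|f(0)\|=\|g(0)\|=1$. Let $h$ be an entire function with simple zeros exactly at the zeros of $F(f)F(g)$. For $s\in\R$ put
$$t(s)=M_{e^s}\bigl(\log\|f\|+\log\|g\|\bigr),\qquad v(s)=d\,t(s)-M_{e^s}(\log|h|).$$
The function $t$ is continuous, nonnegative, nondecreasing and unbounded. The means of $\log|h|$ are nondecreasing as well. Our assumption therefore gives
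\begin{equation}\label{v}
v(s)\ge\varepsilon d\,t(s)-O(1)\quad(s\in\R),\qquad v(s)\le d\,t(s)+O(1)\quad(s\ge0).
\end{equation}
From here on, $O(1)$ may depend on $F,f,g$.

For large $i$ choose $s_i>0$ with $t(s_i)=H^i$. Then $s_i\to\infty$. We claim that
\begin{equation}\label{gap}
s_{i+67}-s_i\ge66(s_{i+1}-s_i)\quad\text{for infinitely many }i.
\end{equation}
Otherwise, sum the opposite inequality over $i_0\le i\le i_1$. The left side of the sum is at least $67s_{i_1+1}-O(1)$, and the right side is at most $66s_{i_1+1}$. This is impossible as $i_1\to\infty$.

Fix $i$ as in (\ref{gap}), and put $\varrho=2(s_{i+1}-s_i)$. For $0\le\vartheta<2\pi$ put
$$\zeta(z)=\exp(s_i+\sqrt{-1}\,\vartheta+\varrho z).$$
Let $\psi_1,\psi_2$ be holomorphic on $|z|<33$, with real parts equal to the Poisson integrals of $\log\|f\circ\zeta\|$ and $\log\|g\circ\zeta\|$ on $|z|=33$. Then $f_1=e^{-\psi_1}f\circ\zeta$ and $f_2=e^{-\psi_2}g\circ\zeta$ have norm at most $1$. Define
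$$\tau(\vartheta)=\tau_0+1+\log\frac1{\|f_1(0)\wedge f_2(0)\|}+\frac1d\log\frac1{|F(f_1(0))F(f_2(0))|}.$$
Both logarithms are nonnegative, and they are finite for almost every $\vartheta$. So Lemma \ref{disc} applies with $\tau=\lfloor\tau(\vartheta)\rfloor$.

We average the resulting inequality over $\vartheta$. By (\ref{gap}), the mean of $\mathrm{Re}\,(\psi_1+\psi_2)(0)$ is at most $t(s_i+33\varrho)\le H^{i+67}$. The means of $\log\|f\wedge g\|$ and $\log|F(f)F(g)|$ on the circles of radii $e^{s_i}$ are bounded below. Hence the mean of $\tau(\vartheta)$ is at most $2H^{i+67}+O(1)$.

Since $\zeta$ is unramified, $\sN^{[1]}(F(f_1)F(f_2))=\sN(h\circ\zeta)$. So the mean of (\ref{main}) gives
$$\frac1{2\pi}\int_0^{2\pi}v(s_i+\varrho\cos\varphi)\,d\varphi-v(s_i)\le2\eta dH^{i+67}+O(1)=\frac d2H^i+O(1).$$
On one third of the circle we have $\cos\varphi\ge1/2$, and there $s_i+\varrho\cos\varphi\ge s_{i+1}$. By (\ref{v}), the left side is therefore at least
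$$\frac{\varepsilon d}3H^{i+1}-dH^i-O(1)=dH^i-O(1).$$
Letting $i\to\infty$ through the indices in (\ref{gap}), we get a contradiction. \hfill$\square$

\section{Proof of Theorem \ref{1.3}}

Take $C=C_{1/3}$, and let $D=\{F=0\}$ satisfy Theorem \ref{1.1} with $\varepsilon=1/3$. Suppose that $g\in\mathcal F(f,D)$ and $g\ne f$. Then $F(g)\not\equiv0$, since $F(f)\not\equiv0$.

First let $m=1$. The functions $F(f)$ and $F(g)$ have the same zero set, so the first main theorem gives
$$N^{[1]}_{F(f)F(g)}(r)\le d\min\{T_f(r),T_g(r)\}+O(1)\le\frac d2\bigl(T_f(r)+T_g(r)\bigr)+O(1).$$
This contradicts Theorem \ref{1.1}, by which the upper limit of the quotient is at least $2d/3$.

Now let $m\ge2$. Choose a point $z_0\in\C^m$ at which $F(f)F(g)\ne0$ and $f\wedge g\ne0$. The indeterminacy sets of $f$ and $g$ have codimension at least two, so almost every complex line through $z_0$ avoids them. Since $f$ is nonconstant, it is nonconstant on almost every such line.

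Choose a line with both properties. The restrictions of $f$ and $g$ to it are distinct holomorphic curves, and the first is nonconstant. They are not contained in $D$, and they have the same inverse image of $D$. This contradicts the case $m=1$. Hence $\mathcal F(f,D)=\{f\}$. \hfill$\square$

\end{document}
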